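\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\K}{K\"{a}hler}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\s}{{\mathbf s}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ca}{\operatorname{Ca}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}

\title{The Calabi flow of finite energy potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

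\maketitle

\section{Introduction}

We determine the dimensions in which the Calabi flow turns every \K\ potential of finite energy into a smooth \K\ metric.

Let $(M,J,\omega)$ be a compact connected \K\ manifold of complex dimension $m$. In \cite{ca} Calabi introduced extremal metrics, together with the equation
\begin{equation}\label{flow}
\partial_t\f=\s(\omega_\f)-\bar\s
\end{equation}
as a way of finding them. Here $\s$ is the scalar curvature and $\bar\s$ is its average. Many examples of extremal metrics have since been obtained by gluing, notably on blow ups by Arezzo and Pacard \cite{ap}, by Arezzo, Pacard and Singer \cite{aps} and by Sz\'ekelyhidi \cite{sz}. These constructions work near the boundary of the \K\ cone, whereas \eqref{flow} makes sense in every class. It is the gradient flow of the Mabuchi energy and it decreases the Mabuchi distance. Its natural domain is therefore the completion of the space $\cH$ of \K\ potentials, which Darvas \cite{da2} identified with the finite energy class $\cE^2$. Streets \cite{st} and Berman, Darvas and Lu \cite{bdl} have shown that \eqref{flow} extends to a contracting semigroup on $\cE^2$, the {\em weak Calabi flow}. Their work left open whether these weak solutions are smooth.

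For smooth initial data there has been decisive progress. On surfaces, long time existence was obtained under a bound on the Sobolev constant by Li, Wang and Zheng \cite{lwz}, following Chen and He \cite{ch2}, and it has now been proved in general \cite{lt}. On ${\mathbb P}^{10}$ a finite time singularity can occur \cite{oa}. For rough data, instantaneous smoothing is known when the initial potential is ${\mathcal C}^{3,\alpha}$ \cite{ch}, or when the initial metric is close to a smooth one in $L^\infty$ \cite{hz}. An element of $\cE^2$ is much more singular than this: it can be unbounded, and its volume form need not be absolutely continuous. The \K-Ricci flow regularizes such data in every dimension \cite{gz}. We prove that the Calabi flow does so if and only if $m\leq 2$.

\section{Statement of the results}

We write $(\cE^q,d_q)$ for the finite energy spaces, recalled in \S 3, and $\f_t$ for the weak Calabi flow starting at $\f_0\in\cE^2$.

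\begin{teor}\label{main1}
Assume that $m\leq 2$. For every $\f_0\in\cE^2$ and every $t>0$ we have $\f_t\in\cH$, and $\f$ is a smooth solution of \eqref{flow} on $M\times(0,\infty)$.

Moreover, if $\f_0^j\to\f_0$ in $\cE^2$, then $\f^j\to\f$ in ${\mathcal C}^\infty(M\times[t_0,t_1])$ for all $0<t_0<t_1$.
\end{teor}

In higher dimensions this fails on every manifold, in every class and for most initial data.

\begin{teor}\label{main2}
Assume that $m\geq 3$ and let $2\leq q<m$. There is a dense $G_\delta$ subset of $\cE^q$ such that, for every $\f_0$ in this subset and every $t\geq0$,
\begin{itemize}
\item[(i)] $\f_t$ does not belong to $\cE^m$, and in particular is unbounded,
\item[(ii)] there is no nonempty open set on which $\omega_{\f_t}$ is a smooth \K\ form.
\end{itemize}
\end{teor}

Replacing $\f_0$ by $\f_1$, we obtain such flows with initial data of finite Mabuchi energy.

The proof of Theorem~\ref{main1} rests on a compactness theorem at the critical exponent. Say that $\s^2$ is {\em uniformly integrable} on a family of metrics if $\int_{\{|\s|>H\}}\s^2$ tends to $0$, uniformly on the family, as $H\to\infty$. We denote by $D\s$ the $J$-anti-invariant part of $\nabla^2\s$. It vanishes exactly for extremal metrics.

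\begin{teor}\label{main3}
Assume that $m=2$. Let $\cF\subset\cH$ be a family of potentials, normalized by $\sup\f=0$, on which the entropy is bounded and $\s^2$ is uniformly integrable.
\begin{itemize}
\item[(i)] There is a constant $C$ such that each metric of the family satisfies
\[
\|f\|_{L^4}^2\leq C\int_M\left(|\nabla f|^2+f^2\right)\qquad\mbox{for all } f\in{\mathcal C}^\infty(M).
\]
\item[(ii)] If in addition $\|D\s\|_{L^2}$ is bounded on $\cF$, then $\cF$ is bounded in ${\mathcal C}^{3,\alpha}$ and its metrics are uniformly equivalent to $\omega$.
\end{itemize}
\end{teor}

The estimates of Chen and Cheng \cite{cc} assume that $\s$ is bounded, and their extension by Li, Zhang and Zheng \cite{lzz} assumes a bound in $L^p$ with $p>m$. The Sobolev bounds used in \cite{clw}, \cite{ch2} require the Calabi energy to lie below a cohomological threshold. No threshold appears in Theorem~\ref{main3}.

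We record two consequences of Theorem~\ref{main1}. The first is an a priori estimate which involves no derivative of the initial metric.

\begin{corol}\label{co1}
Assume that $m\leq2$ and let $R,t>0$. The potentials $\f_t$, where $\f_0\in\cH$ satisfies $\sup|\f_0|\leq R$ and has entropy at most $R$, lie in a compact subset of $\cH$ for the smooth topology.
\end{corol}

The second concerns Calabi's variational problem. The Calabi energy $\Ca$ extends to $\cE^2$ as the square of the slope $|\partial\cM|$ of the Mabuchi energy \cite{xi}. For polarized manifolds, Hisamoto \cite{hi} has shown that this extension has the same infimum as $\Ca$. On surfaces we obtain a pointwise statement and the regularity of minimizers.

\begin{corol}\label{co2}
Assume that $m\leq 2$.
\begin{itemize}
\item[(i)] Every $\f\in\cE^2$ is the limit of a sequence $\f^j\in\cH$ with $\Ca(\f^j)\to|\partial\cM|^2(\f)$.
\item[(ii)] If $\f$ minimizes $|\partial\cM|$ over $\cE^2$, then $\omega_\f$ is a smooth extremal metric.
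\end{itemize}
\end{corol}

\begin{rmk}
The long time existence theorem of \cite{lt} is an input of Theorem~\ref{main1}, and we use only its statement. It is not needed for Theorems~\ref{main2} and \ref{main3}.
\end{rmk}

\begin{rmk}
The auxiliary Monge-Amp\`ere equation of \S 4 is the device of Chen and Cheng \cite{cc}. The identity of \S 5 is the conformal transformation law of the $\sigma_2$-curvature in real dimension four. Its relation with Sobolev constants and volume ratios goes back to Gursky \cite{gu} and to Chang, Qing and Yang \cite{cqy}, and our use of it on level sets is close in spirit to Colding's monotonicity formulas \cite{co}. The rays of \S 8 are the deformations to the normal cone studied by Ross and Thomas \cite{rt}. Comparing a gradient flow with geodesic rays is the method of Xia \cite{xi}.
\end{rmk}

\section{Notation and conventions}

We scale $\omega$ to have volume one. We set $dd^c=2i\partial\bar\partial$ and
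\[
\omega_\f=\omega+dd^c\f,\qquad \mu_\f=\frac{\omega_\f^m}{m!}=e^F\mu,\qquad\mu=\mu_0 .
\]
Unless another measure is displayed, integrals, norms and derivatives refer to the metric $\omega_\f$ under discussion, and $\|\cdot\|_p$ is the $L^p$ norm. If $\rho$ and $\rho_\f$ are the Ricci forms of $\omega$ and $\omega_\f$, then $\rho_\f=\rho-\frac12dd^cF$ and
\begin{equation}\label{lap}
\Delta\f=m-\tr_\f\omega,\qquad\Delta F=2\tr_\f\rho-\s .
\end{equation}
The entropy is $\Ent(\f)=\int F\,d\mu_\f\geq0$ and the Calabi energy is $\Ca(\f)=\int(\s-\bar\s)^2$. The Mabuchi energy is given by Chen's formula
\begin{equation}\label{chen}
\cM=\Ent+\bar\s\,E-2E_\rho ,
\end{equation}
where $E$ and $E_\rho$ vanish at $0$ and have first variations $\int\dot\f\,d\mu_\f$ and $\int\dot\f\,\tr_\f\rho\,d\mu_\f$. Along a smooth solution of \eqref{flow},
\begin{equation}\label{diss}
\frac{d}{dt}\cM=-\Ca,\qquad\frac d{dt}\Ca=-4\int|D\s|^2 .
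\end{equation}
We now list the known results that will be used.

\subsection{Potential theory}
There are constants $\alpha_0,C>0$ such that every $\omega$-psh function $\theta$ satisfies \cite{ti}
\begin{equation}\label{alpha}
\int e^{-\alpha_0(\theta-\sup\theta)}\,d\mu\leq C .
\end{equation}
Every smooth positive probability measure is $\mu_\theta$ for some $\theta\in\cH$ \cite{ya}, and the oscillation of $\theta$ is bounded in terms of the $L^2(\mu)$ norm of the density \cite{ko}.

Let $\psi$ be smooth and let $\xi$ be the largest $\omega$-psh function below $\psi$. Then $\omega+dd^c\psi\geq0$ on $\{\xi=\psi\}$, and \cite{be}
\begin{equation}\label{env}
\mu_\xi={\mathbf 1}_{\{\xi=\psi\}}\,(\omega+dd^c\psi)^m/m! .
\end{equation}
For bounded $\omega$-psh functions, $E$ is increasing, $E(\xi)\leq\sup\xi$, and $E(\xi)-E(\xi')\geq\int(\xi-\xi')\,d\mu_\xi$.

\subsection{The spaces $\cE^q$}
For $q\geq1$, let $d_q$ be the path distance on $\cH$ defined by the norms $\|\dot\f\|_{L^q(\mu_\f)}$. The following facts are due to Darvas \cite{da1}, \cite{da2}. The completion of $(\cH,d_q)$ is the space $\cE^q$ of $\omega$-psh functions of full mass with $\int|\f|^qd\mu_\f<\infty$. The space $\cE^2$ is a Hadamard space, that is, it is complete and CAT(0). On its bounded sets $\sup\f$, $E$ and $E_\rho$ are bounded, and
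\begin{equation}\label{I2}
\int|\f-\psi|^2\,d\mu_\f\leq C\,d_2(\f,\psi)^2 .
\end{equation}
Every $\f\in\cE^q$ is a decreasing limit, and a $d_q$-limit, of elements of $\cH$. If $\f\leq\psi\leq\chi$, then $d_q(\f,\psi)\leq d_q(\f,\chi)$.

Two potentials $\f,\psi\in\cH$ are joined by a weak geodesic $\gamma:[0,1]\to\cE^q$ \cite{chn}. We write $v(\f,\psi)=\dot\gamma_0$. The geodesic is convex in its parameter and increasing in its endpoints, so that
\begin{equation}\label{vel}
\dot\gamma_0\leq\psi-\f\leq\dot\gamma_1,\qquad|v(\f,\psi)-v(\f,\psi')|\leq\sup|\psi-\psi'| .
\end{equation}
The law of $\dot\gamma_0$ under $\mu_\f$ equals the law of $\dot\gamma_1$ under $\mu_\psi$ \cite{bn}, and $\|v(\f,\psi)\|_q=d_q(\f,\psi)$ \cite{da1}. The first variation of $\frac12d_2(\f,\psi)^2$ with respect to $\f$ is $-\int v(\f,\psi)\,\dot\f\,d\mu_\f$ \cite{chn}. By the convexity of $\cM$ \cite{bb},
\begin{equation}\label{conv}
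\cM(\f)-\cM(\psi)\leq\int(\s-\bar\s)\,v(\f,\psi)\,d\mu_\f .
\end{equation}
Finally, given a geodesic ray in $\cE^q$, every point of $\cE^q$ is the origin of a geodesic ray at bounded $d_q$-distance from it \cite{dl}.

\subsection{The flow}
Formula \eqref{chen} extends $\cM$ to a convex lower semicontinuous function on $\cE^2$. Its gradient flow is the weak Calabi flow \cite{bdl}, \cite{ba}. This is a continuous semigroup of maps which do not increase $d_2$, and it agrees with any smooth solution of \eqref{flow} as long as the latter exists. For $t>0$ the value $\cM(\f_t)$ is finite and, for all $\chi\in\cE^2$,
\begin{equation}\label{evi}
\tfrac12d_2(\f_t,\chi)^2-\tfrac12d_2(\f_0,\chi)^2\leq t\left(\cM(\chi)-\cM(\f_t)\right).
\end{equation}
The slope $|\partial\cM|$ is lower semicontinuous, is nonincreasing along the flow, and equals $\Ca^{1/2}$ on $\cH$ \cite{xi}.

\begin{teor}[\cite{ch}]\label{short}
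For initial data in a subset of $\cH$ which is bounded in ${\mathcal C}^{3,\alpha}$ and consists of uniformly equivalent metrics, \eqref{flow} has a solution on a uniform time interval. The metrics remain uniformly equivalent and satisfy uniform ${\mathcal C}^k$ bounds at positive times. Smooth solutions depend continuously on their initial data.
\end{teor}

\begin{teor}[\cite{lt}]\label{long}
If $m=2$ and $\f_0\in\cH$, the smooth solution of \eqref{flow} exists for all $t\geq0$.
\end{teor}

\begin{teor}[\cite{lzz}]\label{lp}
Suppose that on a family in $\cH$ with $\sup\f=0$ the entropy is bounded and, for each $p<\infty$, so is $\|\s\|_p$. Then the family is bounded in ${\mathcal C}^{3,\alpha}$ and its metrics are uniformly equivalent to $\omega$.
\end{teor}

\section{The volume form}

In \S\S 4--6 we assume that $m=2$ and that $\f$ belongs to a family $\cF$ as in Theorem~\ref{main3}. Constants depend on $(M,J,\omega)$ and on $\cF$, but not on $\f$. Uniform integrability will be used in the following form: for $0\leq\eta\leq1$, the integral $\int\eta\,\s^2$ is small as soon as $\int\eta$ is small.

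Fix $A>1$ with $-(A-1)\,\omega\leq2\rho\leq(A-1)\,\omega$, and set
\[
u_\pm=\pm F-A\f\geq\pm F,\qquad Q_0=|\s|+2A .
\]
By \eqref{lap},
\begin{equation}\label{upm}
\Delta u_\pm\geq\tr_\f\omega-Q_0 .
\end{equation}

\begin{lemma}\label{vol}
For every $p\geq1$ we have $\int e^{pu_\pm}(d\mu+d\mu_\f)\leq C_p$. Moreover $|\f|\leq C$ and, for every Borel set $U$,
\[
\mu(U)^2\leq C\mu_\f(U),\qquad\mu_\f(U)^2\leq C\mu(U).
\]
\end{lemma}

\begin{proof}
Let $u=u_\pm$. We have $\int|F|\,d\mu_\f\leq\Ent(\f)+2/e$. Jensen's inequality and \eqref{alpha} give $\alpha_0\int|\f|\,d\mu_\f\leq\Ent(\f)+C$. Hence $\mu_\f\{u>l\}\leq C/l$ for $l>0$. Given $\e\in(0,1)$, we can therefore choose $l$, independent of $\f$, such that $\int_{\{u\geq l\}}Q_0^2\leq\e^2$.

Choose a smooth function $h>0$ with $h>Q_0$ on $\{u\geq l\}$ and $\int h^2=4\e^2$. Solve
\[
\mu_\theta=\frac{h^2}{4\e^2}\,\mu_\f,\qquad\sup\theta=0 .
\]
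The arithmetic-geometric mean inequality gives $\tr_\f\omega_\theta\geq h/\e$. So, on $\{u\geq l\}$,
\[
\Delta(u+\e\theta)\geq(1-\e)\tr_\f\omega+h-Q_0>0 .
\]
The maximum of $u+\e\theta$ is attained outside this set, and hence $u\leq l-\e\theta$ on $M$. Taking $\e\leq\alpha_0/p$ and using \eqref{alpha}, we bound $\int e^{pu}d\mu$ for every $p$.

Since $d\mu_\f=e^Fd\mu$ and $\pm F\leq u_\pm$, the other integral bounds follow from the Cauchy-Schwarz inequality. The bound on $\f$ is Ko\l odziej's estimate.
\end{proof}

\begin{lemma}\label{L2}
We have $\|\Ric\|_2+\|\tr_\f\omega\|_2+\|\Delta F\|_2\leq C$.
\end{lemma}

\begin{proof}
On a \K\ surface,
\begin{equation}\label{c1}
\rho_\f\wedge\rho_\f=\left(\tfrac14\s^2-\tfrac12|\Ric|^2\right)\mu_\f .
\end{equation}
The integral of the left hand side is topological, which gives the first bound.

For a large fixed $A'$, the Chern-Lu inequality and \eqref{lap} show that $f=e^{-A'\f}\tr_\f\omega$ satisfies
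\[
\Delta f\geq f\,\Delta\log f\geq f\left(\tr_\f\omega-C-C|\Ric|\right).
\]
Integrating, and using the bound on $\f$, we get $\|\tr_\f\omega\|_2^2\leq C\|\tr_\f\omega\|_2$. The last bound now follows from \eqref{lap}.
\end{proof}

\section{A conformal identity and the Ricci curvature}

Let $v>0$ be a smooth function on a closed Riemannian $4$-manifold. We set
\[
w=\log v,\qquad P=|\nabla w|^2,\qquad b=\frac{\Delta v}{v}=\Delta w+P,
\]
\[
B=\nabla^2w-dw\otimes dw+\tfrac12Pg,\qquad G=\Ric-\tfrac12\s g .
\]
Note that $|G|=|\Ric|$. For $a\in\mathbb R$ we put $\eta_a=\min(1,e^{(w-a)/10})$.

\begin{lemma}\label{flux}
We have
\begin{equation}\label{id}
\tfrac12\Delta P=|B|^2-b^2-\ip{G,B}+\dv\left(b\,\nabla w+G\,\nabla w\right).
\end{equation}
Furthermore, with a universal constant $C$,
\begin{equation}\label{band}
\int_{\{w>a\}}|B|^2+\int_{\{a-1<w<a\}}P^2\leq C\int\eta_a\left(b^2+|\Ric|^2\right).
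\end{equation}
\end{lemma}

\begin{proof}
Expanding the square gives $|B|^2=|\nabla^2w|^2-\ip{\nabla P,\nabla w}+Pb$. Inserting this and $\Delta w=b-P$ in Bochner's formula, we find
\[
\tfrac12\Delta P=|B|^2-b^2+\dv(b\,\nabla w)+\Ric(\nabla w,\nabla w).
\]
Since $\dv G=0$ and $\tr G=-\s$, we also have
\[
\dv(G\,\nabla w)=\ip{G,\nabla^2w}=\ip{G,B}+\Ric(\nabla w,\nabla w).
\]
This proves \eqref{id}.

Multiply \eqref{id} by $\eta=\eta_a$, regarded as a Lipschitz function of $w$, and integrate by parts. As $\frac12\ip{\nabla P,\nabla w}=B(\nabla w,\nabla w)+\frac12P^2$, we obtain
\[
\int\eta|B|^2+\tfrac12\int\eta'P^2=\int\eta\left(b^2+\ip{G,B}\right)+\int\eta'\left(bP+(G-B)(\nabla w,\nabla w)\right).
\]
We have $0\leq\eta'\leq\eta/10$, and so $\eta'|B|P\leq\frac15\eta|B|^2+\frac18\eta'P^2$. The other terms containing $B$ or $P$ are absorbed by Young's inequality. Thus $\int(\eta|B|^2+\eta'P^2)\leq C\int\eta\,(b^2+|G|^2)$, and \eqref{band} follows.
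\end{proof}

The hypothesis of Theorem~\ref{main3} concerns only $\s$. The next result shows that the Ricci curvature cannot concentrate on the high level sets of a subsolution either.

\begin{prop}\label{ricci}
Given $R,\e>0$, there is a constant $L$ with the following property. Let $\f\in\cF$, let $f\geq0$ be of class ${\mathcal C}^2$ and let $Q\geq0$ be continuous. Assume that
\[
-\Delta f\leq Qf,\qquad\|Q\|_2\leq R,\qquad\int(1+Q)f\leq R .
\]
Then $\int_{\{f>L\}}|\Ric|^2\leq\e$.
\end{prop}

\begin{proof}
We introduce two large parameters, first $p$ and then $N$. In this proof $C$ may depend on $R$, but not on $p$ or $N$.

\smallskip
{\em Step 1. A common majorant for $f$ and $e^{p|F|}$.} Let $f_p=e^{pu_+}+e^{pu_-}$. By \eqref{upm}, $-\Delta f_p\leq pQ_0f_p$. Put
\[
h_0=(1+Q)f+(1+pQ_0)f_p .
\]
Choose a smooth $h$ with $h_0\leq h\leq2h_0$, and solve $(1-\Delta)v=h$. The maximum principle gives $v\geq f+f_p$. Therefore, in the notation above,
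\begin{equation}\label{maj}
p|F|\leq w,\qquad|b|\leq2(1+Q+pQ_0).
\end{equation}
By Lemma~\ref{vol}, $\int v=\int h$ is bounded by a constant $C_p$ depending on $p$ and $R$. Hence $\int\eta_a\leq C_pe^{-a/10}$.

By uniform integrability, if $N$ is large in terms of $p$, then $p^2\int\eta_aQ_0^2\leq1$ for all $a\geq N$. For such $N$, \eqref{band} and Lemma~\ref{L2} give
\begin{equation}\label{bds}
\int_{\{w>N\}}\left(|B|^2+b^2+|G|^2\right)\leq C,\qquad\int_{\{N<w<4N\}}P^2\leq CN .
\end{equation}

\smallskip
{\em Step 2. The gradient of $F$.} Let $\zeta=\zeta(w)$ take values in $[0,1]$, be supported in $\{N<w<4N\}$ and equal $1$ on $\{2N\leq w\leq3N\}$. We may assume $|\zeta'|\leq C/N$ and $|\zeta''|\leq C/N^2$. On the support of $\zeta$, \eqref{maj} gives $|F|\leq K:=4N/p$. We estimate
\[
I=\int\zeta^2P\,|\nabla F|^2
\]
by multiplying \eqref{id} by $\zeta^2F^2$ and integrating.

The left hand side becomes
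\[
\tfrac12\int P\,\Delta(\zeta^2F^2)=I+\int P\zeta^2F\Delta F+4\int P\zeta F\ip{\nabla\zeta,\nabla F}+\tfrac12\int PF^2\Delta\zeta^2 .
\]
We have $|\nabla\zeta|\leq CN^{-1}P^{1/2}$ and $|\Delta\zeta^2|\leq CN^{-1}(P+|b|)$. By \eqref{bds} and Lemma~\ref{L2}, the last three terms are bounded in absolute value by $CK\sqrt N$, $CK\sqrt I$ and $CK^2$ respectively.

The right hand side is at most
\[
CK^2+C\int_{\{N<w<4N\}}\left(K\zeta|\nabla F|+K^2N^{-1}P^{1/2}\right)\left(|b|+|G|\right)P^{1/2},
\]
and this is at most $CK^2+CK\sqrt I$. We conclude that
\begin{equation}\label{carl}
I\leq C\left(K^2+K\sqrt N\right).
\end{equation}

\smallskip
{\em Step 3. The first Chern form.} Let $\chi=\chi(w)$ increase from $0$ at $w=2N$ to $1$ at $w=3N$, with $|\chi'|\leq2/N$. Since $\rho_\f^2-\rho^2=-\frac12dd^cF\wedge(\rho+\rho_\f)$, Stokes' theorem gives
\[
\int\chi\,\rho_\f^2=\int\chi\,\rho^2+\tfrac12\int d\chi\wedge d^cF\wedge(\rho+\rho_\f).
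\]
By Lemma~\ref{L2}, $\rho+\rho_\f$ is bounded in $L^2$. So the last term is at most $C\sqrt I/N$ in absolute value. From \eqref{c1} and \eqref{carl} we deduce
\[
\int_{\{w>3N\}}|\Ric|^2\leq\tfrac12\int_{\{w>2N\}}\s^2+C\mu\{w>2N\}+C\left(\frac1{p^2}+\frac1{p\sqrt N}\right)^{1/2}.
\]
Choose $p$ so that the last term is at most $\e/2$ for all $N\geq1$. Since $\mu_\f\{w>2N\}\leq C_pe^{-2N}$, uniform integrability and Lemma~\ref{vol} allow us to choose $N$ so that the other two terms add up to at most $\e/2$. As $f\leq v$, we can take $L=e^{3N}$.
\end{proof}

\section{The Sobolev inequality and compactness}

If the Sobolev constant is large, a small potential $W$ creates a positive solution of $\Delta v=(1-W)v$. We exclude this by comparing $\log v$ with a psh function.

\begin{prop}\label{small}
There is $c_0>0$ with the following property. Let $\f\in\cF$, and let $W\geq0$ and $v>0$ be smooth functions with $\Delta v=(1-W)v$. Then $\|W\|_2\geq c_0$.
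\end{prop}

\begin{proof}
Fix $\lambda=12/\alpha_0$. Let $\e\in(0,1)$ be a constant to be fixed below in terms of $\lambda$, and assume that $\|W\|_2\leq\e$. Normalize $\int v=1$, so that $\int Wv=1$ as well. We claim that $\|v\|_2\leq C$. This gives $1\leq C\|W\|_2$, which proves the proposition.

We use the notation of \S 5, with $b=1-W$. We have $\mu_\f\{w>a\}\leq e^{-a}$ and $\int\eta_a\leq e^{-a/10}$. Proposition~\ref{ricci}, applied with $f=v$, $Q=W$ and $R=2$, yields a uniform $a_0$ such that
\[
\int\eta_a\left(b^2+|\Ric|^2\right)\leq4\e^2\qquad\mbox{for }a\geq a_0-2 .
\]
By \eqref{band}, there is a universal $C_1$ such that
\begin{equation}\label{thin}
\int_{\{|w-a|<2\}}\left(P^2+b^2\right)\leq C_1\e^2\qquad\mbox{for }a\geq a_0 .
\end{equation}

Fix a smooth concave nondecreasing function $\tau$ with $\tau(x)=x$ for $x\leq-1$ and $\tau(x)=0$ for $x\geq1$. Put $w_a=a+\tau(w-a)$. Then $w_a\leq a$, with equality on $\{w\geq a+1\}$, and
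\[
0\leq w_a-w_{a-1}\leq{\mathbf 1}_{\{w>a-2\}} .
\]
Let $\xi_a$ be the largest $\omega$-psh function below $\f-\lambda w_a$. By \eqref{env} and the arithmetic-geometric mean inequality,
\[
\mu_{\xi_a}\leq\left(1-\tfrac\lambda2\Delta w_a\right)^2\mu_\f .
\]
On $\{w>a-2\}$, the function $|\Delta w_a|$ is at most a universal multiple of $(P+|b|)\,{\mathbf 1}_{\{w<a+1\}}$. Hence \eqref{thin} gives, with $C_2$ universal,
\[
\mu_{\xi_a}\{w>a-2\}\leq2e^{2-a}+C_2\lambda^2\e^2 .
\]
We fix $\e$ so that $C_2\lambda^2\e^2\leq1/4$, and we may assume $a_0\geq5$. The right hand side is then at most $1/2$ for $a\geq a_0$.

The measure $\mu_{\xi_a}$ is carried by the set where $\xi_a=\f-\lambda w_a$, while $\xi_{a-1}\leq\f-\lambda w_{a-1}$ everywhere. Consequently, for $a\geq a_0$,
\[
E(\xi_a)-E(\xi_{a-1})\geq\int(\xi_a-\xi_{a-1})\,d\mu_{\xi_a}\geq-\lambda\,\mu_{\xi_a}\{w>a-2\}\geq-\frac\lambda2 .
\]
Also $\xi_a\geq\inf\f-\lambda a$, which bounds $E(\xi_a)$ from below for $a\leq a_0$. Summing, we get
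\[
\sup\xi_a\geq E(\xi_a)\geq-C-\lambda a/2 .
\]
On the other hand $\xi_a\leq-\lambda a$ on $\{w>a+1\}$. By \eqref{alpha}, this set has $\mu$-measure at most $Ce^{-\alpha_0\lambda a/2}=Ce^{-6a}$. By Lemma~\ref{vol}, its $\mu_\f$-measure is at most $Ce^{-3a}$. Thus $\int v^2\leq C$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
(i) Suppose that $\int(|\nabla f|^2+f^2)<c\|f\|_4^2$ for some smooth $f$ and some $c<c_0$. Let $W_0=cf^2/\|f\|_4^2$. Then $\|W_0\|_2=c$, and the first eigenvalue of $1-\Delta-W_0$ is negative. Hence the first eigenvalue of $1-\Delta-\kappa W_0$ vanishes for some $\kappa\in(0,1)$. Its positive eigenfunction contradicts Proposition~\ref{small}.

\smallskip
(ii) We first show that for every $\e>0$ there is a uniform $C_\e$ such that
\begin{equation}\label{form}
\int|\Ric|\,f^2\leq\e\int|\nabla f|^2+C_\e\int f^2\qquad\mbox{for all }f\in W^{1,2}.
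\end{equation}
Let $Q=|\Ric|/\e$. Let $-\kappa\leq0$ be the first eigenvalue of $-\Delta-Q$, and let $f>0$ be the eigenfunction with $\|f\|_2=1$. We have to bound $\kappa$.

Since $-\Delta f\leq Qf$, Proposition~\ref{ricci} applies with $R$ depending only on $\e$. Let $C_S$ be the constant in (i). We obtain a uniform $L$ such that the $L^2$ norm of $Q$ on $\{f>L\}$ is at most $1/C_S$. Then
\[
\|\nabla f\|_2^2+\kappa=\int Qf^2\leq C_S^{-1}\|f\|_4^2+L^2\|Q\|_2\leq\|\nabla f\|_2^2+1+L^2\|Q\|_2 .
\]
This proves \eqref{form}.

The vector field $Z=J\nabla\s$ is divergence free. The symmetric part of $\nabla Z$ corresponds to $D\s$, and its skew part to the $J$-invariant part of $\nabla^2\s$. Integrating $\dv(\nabla_ZZ)$ therefore gives
\[
\int|\nabla^2\s|^2=2\int|D\s|^2+\int\Ric(\nabla\s,\nabla\s).
\]
Apply \eqref{form} to $f=|\nabla\s|$ with $\e=1/2$. We find
\[
\|\nabla^2\s\|_2^2\leq C+C\|\nabla\s\|_2^2\leq C+C\|\s\|_2\|\nabla^2\s\|_2 .
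\]
So $\nabla^2\s$ and $\nabla\s$ are bounded in $L^2$, and by (i) $\nabla\s$ is bounded in $L^4$. Applying (i) to $\s^k$, we get
\[
\|\s^k\|_4\leq C\left(k\|\nabla\s\|_4+\|\s\|_4\right)\|\s^{k-1}\|_4 .
\]
By induction $\|\s\|_p$ is bounded for every finite $p$, and Theorem~\ref{lp} concludes the proof.
\end{proof}

\section{Smoothing on surfaces}

We now prove Theorem~\ref{main1}. The case $m=1$ follows from the case $m=2$ by taking the product with an elliptic curve, since pulling back potentials preserves $d_2$ and \eqref{flow}. So let $m=2$.

Let $\f^j_0\in\cH$ converge to $\f_0$ in $\cE^2$. By Theorem~\ref{long} the flows $\f^j_t$ are smooth, and $d_2(\f^j_t,\f_t)\to0$ for every $t$. We write $\Ca_j(t)=\Ca(\f^j_t)$, and $\s_j$ for the scalar curvature of $\f^j_t$.

Fix a compact interval in $(0,\infty)$. On it the potentials $\f^j_t$ stay in a bounded set of $\cE^2$, so $\cM(\f^j_t)$ is bounded below by \eqref{chen}. It is bounded above by \eqref{evi} with $\chi=0$. Hence the entropy is bounded. By \eqref{diss},
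\[
\tfrac t2\Ca_j(t)\leq\cM(\f^j_{t/2})-\cM(\f^j_t),
\]
so the nonincreasing functions $\Ca_j$ are bounded on this interval as well. Passing to a subsequence, we may assume that they converge pointwise on $(0,\infty)$ to a nonincreasing function $\Ca_\infty$.

\begin{lemma}\label{ui}
If $\Ca_\infty$ is continuous at $t$, then $\s^2$ is uniformly integrable on the family $\{\f^j_t\}$.
\end{lemma}

\begin{proof}
Given $\e>0$, choose $\tau>0$ with $\Ca_\infty(t)-\Ca_\infty(t+\tau)<\e^2$. Put
\[
x_j=\f^j_t,\qquad y_j=\f^j_{t+\tau},\qquad v_j=v(x_j,y_j).
\]
Let $\overline{\Ca}_j$ be the average of $\Ca_j$ over $[t,t+\tau]$. By \eqref{conv} and \eqref{diss},
\[
\int(\s_j-\bar\s)\,v_j\,d\mu_{x_j}\geq\tau\,\overline{\Ca}_j .
\]
The distance from $x_j$ to $y_j$ is at most the length of the flow line, so $\int v_j^2\,d\mu_{x_j}\leq\tau^2\,\overline{\Ca}_j$. Expanding the square, we obtain for large $j$
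\begin{equation}\label{close}
\int\left(\s_j-\bar\s-\frac{v_j}\tau\right)^2d\mu_{x_j}\leq\Ca_j(t)-\overline{\Ca}_j<\e^2 .
\end{equation}

It remains to control the tails of $v_j$. We use \eqref{vel} at $x_j$ for its positive part. For its negative part we use \eqref{vel} at $y_j$, together with the equality of the laws of the velocity at the two ends. This gives, for $K>0$,
\[
\int(|v_j|-K)_+^2\,d\mu_{x_j}\leq\int(y_j-x_j-K)_+^2\,d\mu_{x_j}+\int(x_j-y_j-K)_+^2\,d\mu_{y_j}.
\]
The sequences $x_j$ and $y_j$ converge in $\cE^2$, so they are bounded above by a constant $C_0$. Given $\delta>0$, there are fixed $x,y\in\cH$ with $d_2(x_j,x)<\delta$ and $d_2(y_j,y)<\delta$ for large $j$. Take $K=C_0+\sup|x|+\sup|y|$. Then
\[
(y_j-x_j-K)_+\leq|x_j-x|,\qquad(x_j-y_j-K)_+\leq|y_j-y| .
\]
By \eqref{I2}, the sum of the two integrals is at most $C\delta^2$. Choosing $\delta=\e\tau$ and using \eqref{close}, we see that for large $j$ the function $\s_j$ lies within $C\e$, in $L^2$, of a function bounded by $|\bar\s|+K/\tau$. This proves the lemma.
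\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $0<t_0<t_1$. By \eqref{diss} and Fatou's lemma, $\liminf_j\|D\s_j\|_2$ is finite at almost every positive time. Choose such a time $t<t_0$ at which $\Ca_\infty$ is continuous. Pass to a subsequence on which $\|D\s_j\|_2$ is bounded at time $t$.

The numbers $\sup\f^j_t$ are bounded. By Lemma~\ref{ui} and Theorem~\ref{main3}, the potentials $\f^j_t$ are bounded in ${\mathcal C}^{3,\alpha}$ and their metrics are uniformly equivalent. By Theorem~\ref{short}, there is $t'\in(t,t_0)$ such that the $\f^j_{t'}$ lie in a compact subset of $\cH$. Their $d_2$-limit is $\f_{t'}$. So $\f_{t'}\in\cH$, and the convergence holds in ${\mathcal C}^\infty$.

By Theorem~\ref{long}, the weak flow is smooth on $[t',\infty)$. By continuous dependence, $\f^j\to\f$ in ${\mathcal C}^\infty(M\times[t_0,t_1])$ along our subsequence. The argument applies to any subsequence of the original one, so the whole sequence converges.

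Since $\cH$ is dense in $\cE^2$, this proves the first assertion, and the second one when the $\f^j_0$ are smooth. For general $\f^j_0$, what we have just proved lets us approximate each of them within $1/j$ by a smooth potential whose flow is within $1/j$ of $\f^j$ in ${\mathcal C}^j(M\times[1/j,j])$. The general case follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co1}]
The set of initial data is relatively compact for $d_1$ \cite{bbegz}. On this set $|v(\f,\psi)|\leq2R$ by \eqref{vel}, so $d_2^2\leq2R\,d_1$. It is therefore relatively compact in $\cE^2$. By Theorem~\ref{main1}, the map $\f_0\mapsto\f_t$ is continuous from $\cE^2$ to $\cH$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co2}]
Let $\f_t$ be the flow starting at $\f$. The slope is lower semicontinuous and nonincreasing along the flow. Hence $\Ca(\f_t)\to|\partial\cM|^2(\f)$ as $t\to0$, which is (i).

If $\f$ is a minimizer, then $\Ca(\f_t)$ is constant for $t>0$, and by \eqref{diss} each $\omega_{\f_t}$ is extremal. The flow of an extremal metric consists of its pullbacks under the automorphisms $\Phi_t$ generated by $\nabla\s$. By uniqueness, $\omega_{\f_t}=\Phi_{t-1}^*\omega_{\f_1}$ for all $t>0$. Letting $t\to0$, we get $\omega_\f=\Phi_{-1}^*\omega_{\f_1}$.
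\end{proof}

\section{Rays concentrated at a point}

In this section $m$ is arbitrary. Fix $p\in M$. We choose complex coordinates $z$ centered at $p$, and $\f_p\in\cH$ such that $\omega_{\f_p}=dd^c|z|^2$ near $p$. This is achieved by cutting off the higher order terms of a local potential.

For small $a>0$ and for $r\geq0$, let $\ell_r=\f_p$ outside $\{|z|^2<a\}$, and inside this ball set
\[
\ell_r-\f_p+|z|^2=
\begin{cases}
e^r|z|^2-ar&\mbox{if }|z|^2\leq ae^{-r},\\[1mm]
a\log(|z|^2/a)+a&\mbox{if }ae^{-r}\leq|z|^2\leq a .
\end{cases}
\]
Regard $r$ as the real part of a complex variable. The function $\ell$ is ${\mathcal C}^{1,1}$, and in each of the three regions its local potential has a semipositive and degenerate complex Hessian in all the variables. So $r\mapsto\ell_r$ is a geodesic ray. It is associated with the degeneration of $M$ to the union of its blow up at $p$ and a copy of ${\mathbb P}^m$.

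The initial velocity is $-(a-|z|^2)_+$. Therefore
\begin{equation}\label{speed}
d_q(\ell_0,\ell_r)=c_q\,a^{1+m/q}\,r\qquad\mbox{for }q\geq1,
\end{equation}
where $c_q>0$ does not depend on $a$.

We compute $\cM(\ell_r)-\cM(\f_p)$ from \eqref{chen}, with $\omega_{\f_p}$ as reference metric. The density of $\mu_{\ell_r}$ is $e^{mr}$ on the inner ball, $0$ on the annulus and $1$ outside. The inner ball has mass $ca^m$, so the entropy is $mca^mr$. The term $E$ is $O(a^{m+1}r)$. The term $E_\rho$ vanishes, because the reference metric is flat near $p$. Thus
\begin{equation}\label{slope}
\cM(\ell_r)\leq\cM(\f_p)+Ca^m\,r .
\end{equation}

For $\f\in\cE^2$ we define
\[
\cB_{p,a}(\f)=\lim_{r\to\infty}\frac{d_2(\f,\ell_r)^2-d_2(\f_p,\ell_r)^2}{2r}.
\]
This is the Busemann function of the ray, multiplied by its speed $c_2a^{1+m/2}$. In particular it is continuous on $\cE^2$. In a Hadamard space, the limit does not change if $\ell_r$ is replaced by points at bounded distance from it.

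\begin{lemma}\label{buse}
Let $2\leq q<\infty$. There are constants $c,C>0$, independent of $a$, such that the following hold.
\begin{itemize}
\item[(i)] Along every weak Calabi flow, $\cB_{p,a}(\f_t)\leq\cB_{p,a}(\f_0)+Ca^mt$.
\item[(ii)] Given $\f\in\cE^q$ and $\delta>0$, there is $\f'\in\cE^q$ with $d_q(\f,\f')=\delta$ and
\[
\cB_{p,a}(\f')=\cB_{p,a}(\f)-c\,\delta\,a^{m+1-m/q}.
\]
\item[(iii)] For $\f\in\cE^q$ we have $|\cB_{p,a}(\f)|\leq Ca^{m+1-m/q}\,d_q(\f,\f_p)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $\chi=\ell_r$ in \eqref{evi} and use \eqref{slope}. Then divide by $r$ and let $r\to\infty$.

(ii) Let $\ell'$ be the geodesic ray from $\f$ at bounded $d_q$-distance from $\ell$. It is also at bounded $d_2$-distance from $\ell$, and it has the same speeds \eqref{speed}. Hence
\[
\cB_{p,a}(\ell'_r)=\cB_{p,a}(\f)-c_2^2\,a^{m+2}\,r .
\]
Take $\f'=\ell'_r$, where $r$ is defined by $c_qa^{1+m/q}r=\delta$.

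(iii) Let $y_r\in\cH$ be such that $\sup|y_r-\ell_r|$ is bounded independently of $r$. For a smooth path $\chi_\lambda$ in $\cH$, the first variation formula gives
\begin{equation}\label{var}
\cB_{p,a}(\chi_1)-\cB_{p,a}(\chi_0)=-\lim_{r\to\infty}\frac1r\int_0^1\!\!\int v(\chi_\lambda,y_r)\,\dot\chi_\lambda\,d\mu_{\chi_\lambda}\,d\lambda .
\end{equation}
Let $q'$ be the exponent conjugate to $q$. By \eqref{speed} and the triangle inequality,
\[
\|v(\chi_\lambda,y_r)\|_{q'}=d_{q'}(\chi_\lambda,y_r)\leq c_{q'}\,a^{m+1-m/q}\,r+O(1).
\]
By H\"older's inequality, \eqref{var} is bounded by $c_{q'}a^{m+1-m/q}$ times the $d_q$-length of the path. Since $\cB_{p,a}(\f_p)=0$, this proves (iii) on $\cH$, and on $\cE^q$ by density.
\end{proof}

We also need to know that $\cB_{p,a}$ is local at points where the metric is smooth. We write $\widetilde{\max}$ for a regularized maximum with sufficiently small regularization parameter.

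\begin{lemma}\label{local}
Let $\f\in\cE^2$, and assume that $\omega_\f$ is a smooth \K\ form near $p$. Then there is $\chi\in\cH$ such that $\cB_{p,a}(\f)=\cB_{p,a}(\chi)$ for all small $a$.
\end{lemma}

\begin{proof}
Let $\vartheta_0$ be a cutoff function equal to $1$ near $p$ and supported in the coordinate chart. For $c$ small and $K$ large, the function
\[
\chi=\widetilde{\max}\left(\f,\;c\,\vartheta_0\log|z|^2+K\right)
\]
belongs to $\cH$, satisfies $\chi\geq\f$, and equals $\f$ on a neighborhood $U$ of $p$.

Next we approximate $\f$ without changing it near $p$. Let $0\leq\vartheta\leq1$ be a cutoff function supported in $U$ and equal to $1$ on a neighborhood $U_1\subset\{|z|<1\}$ of $p$. Let $\psi_j\in\cH$ decrease strictly to $\f$. By Dini's theorem, $\delta_j=2\sup_{\operatorname{supp}\vartheta}(\psi_j-\f)$ tends to $0$. For a large fixed $C$ and all large $j$, the function
\[
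\psi_j'=(1-C\delta_j)\psi_j+C\delta_j\chi-\delta_j\vartheta
\]
belongs to $\cH$. It is smaller than $\f$ where $\vartheta=1$ and larger than $\f$ where $\vartheta=0$. Hence $\chi_j=\widetilde{\max}(\f,\psi'_j)$ belongs to $\cH$ and equals $\f$ on $U_1$. For each fixed $k$ we have $\f\leq\chi_j\leq\psi_k+o(1)$ as $j\to\infty$. Therefore $\chi_j\to\f$ in $\cE^2$.

It suffices to show that $\cB_{p,a}(\chi_j)=\cB_{p,a}(\chi)$ for all $a$ below a bound independent of $j$. Let $0\leq\vartheta_1\leq1$ be a cutoff function supported in $U_1$ and equal to $1$ near $p$. For large $r$ put
\[
k_r=\widetilde{\max}\left(a\,\vartheta_1\log|z|^2,\,-ar\right).
\]
This function is smooth, nonpositive and supported in $U_1$. If $a$ is small, then $\chi'+k_r\in\cH$ for every $\chi'\in\cH$ which equals $\f$ on $U_1$. Moreover $y_r=\chi+k_r$ differs from $\ell_r$ by a function bounded independently of $r$.

Apply \eqref{var} to the segment $\chi^\lambda=(1-\lambda)\chi+\lambda\chi_j$. Its derivative vanishes on $U_1$. The geodesic from $\chi^\lambda$ to $\chi^\lambda+k_r$ lies between its endpoints, so its velocity vanishes outside $U_1$. By \eqref{vel}, it follows that
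\[
|v(\chi^\lambda,y_r)|\leq\sup|\chi-\chi_j|\qquad\mbox{outside }U_1 .
\]
The double integral in \eqref{var} is thus bounded independently of $r$, and the limit is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
For $p\in M$ and an integer $N\geq1$, let
\[
{\mathcal O}_{p,N}=\left\{\f\in\cE^q\;:\;\cB_{p,a}(\f)<-Na^m\mbox{ for some }a<1/N\right\}.
\]
This set is open in $\cE^q$, because $d_2\leq d_q$.

It is also dense. Indeed, let $\f\in\cH$ and $\delta>0$. Lemma~\ref{buse}(iii) with exponent $m$ gives $|\cB_{p,a}(\f)|\leq C_\f\,a^m$. By Lemma~\ref{buse}(ii), there is $\f'$ at $d_q$-distance $\delta$ from $\f$ with
\[
a^{-m}\,\cB_{p,a}(\f')\leq C_\f-c\,\delta\,a^{1-m/q}.
\]
Since $q<m$, the right hand side is smaller than $-N$ when $a$ is small.

Let $S\subset M$ be countable and dense. By Baire's theorem, the intersection of the ${\mathcal O}_{p,N}$ over $p\in S$ and $N\geq1$ is a dense $G_\delta$ in $\cE^q$. If $\f_0$ belongs to it, Lemma~\ref{buse}(i) shows that
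\[
\liminf_{a\to0}\;a^{-m}\,\cB_{p,a}(\f_t)=-\infty\qquad\mbox{for all }p\in S\mbox{ and all }t\geq0 .
\]
By Lemma~\ref{buse}(iii), $a^{-m}\cB_{p,a}$ stays bounded as $a\to0$ at each element of $\cE^m$. This proves (i). By Lemma~\ref{local}, it also stays bounded at each potential which defines a smooth \K\ form near $p$. Since $S$ is dense, this proves (ii).
\end{proof}

\section{Examples and Comments}

\subsection{Blow ups of projective spaces}
Let $M$ be the blow up of ${\mathbb P}^m$ at $n\leq m+1$ linearly independent points, with one of the classes in which Arezzo, Pacard and Singer \cite{aps} construct an extremal metric.

When $m=2$, the flow from any potential in $\cE^2$ is smooth at positive times. The convergence results of \cite{lt} for smooth initial data therefore apply to it.

When $m\geq3$, take $n=m+1$ and equal weights, so that the class contains a metric of constant scalar curvature. Every weak flow of finite Mabuchi energy then converges in $d_1$ to a minimizer of $\cM$ \cite{bdl}. By Theorem~\ref{main2}, this convergence is in general neither uniform nor smooth on any open set. The same happens in the Fubini-Study class of ${\mathbb P}^m$.

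\subsection{The critical dimension}
By \eqref{speed} and \eqref{slope}, the Mabuchi energy grows along the ray $\ell$ at a rate of order at most $a^{m/2-1}$ per unit of $d_2$-length. This bounds the speed at which the flow can undo a displacement along the ray. As $a\to0$ the bound tends to $0$ precisely when $m\geq3$.

For $m=2$ the same rays show that the bound on $\sup|\f_0|$ in Corollary~\ref{co1} cannot be replaced by a bound in $\cE^2$. Given $T>0$, take $\f_0=\ell_r$ with $r=R/a^2$, where $R$ is large in terms of $T$. As $a\to0$, these potentials have bounded entropy and remain bounded in $\cE^2$. Lemma~\ref{buse}(i) gives $\cB_{p,a}(\f_t)\leq-a^2$ for $t\leq T$. Lemma~\ref{buse}(iii) with $q=4$ then gives $d_4(\f_t,\f_p)\geq c\,a^{-1/2}$. So $\sup|\f_t|$ is not uniformly bounded.

\subsection{What is not proved}
Theorem~\ref{main2} uses unbounded initial data. It does not decide whether a smooth solution can become singular in finite time when $3\leq m\leq9$. Nor do our results describe the behavior as $t\to\infty$ on a surface whose \K\ class contains no extremal metric, since the entropy bound in Theorem~\ref{main3} is then unavailable.

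\end{document}
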